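\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Critical Carleman estimates for Grushin operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Carleman estimate, Grushin operator, unique continuation, critical potential, Laguerre semigroup, Liouville number}
\subjclass[2020]{Primary 35H20, 35B60; Secondary 33C45}

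\begin{abstract}
Let $\Delta_\alpha=\Delta_x+|x|^{2\alpha}\Delta_y$ on $\R^{n+m}$, and let $Q=n+(\alpha+1)m$. We prove a Carleman inequality for $\Delta_\alpha$ between the Sobolev exponents $2Q/(Q+2)$ and $2Q/(Q-2)$, with no degenerate weight. For every rational $\alpha>0$ and all $n,m\ge1$, it yields strong unique continuation for $-\Delta_\alpha+V$ with $V$ in the optimal class $L^{Q/2}_{\rm loc}$, and also with Hardy potentials of any size. For every real $\alpha>0$ we obtain the range $V\in L^r_{\rm loc}$, $r>Q/2$. The endpoint depends on the arithmetic of $\alpha$: it holds in all dimensions if and only if $\alpha$ is rational or a Liouville number.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A differential inequality has the strong unique continuation property if none of its nontrivial solutions vanishes to infinite order at a point. For $|\Delta u|\le|Vu|$ the subject begins with Carleman's theorem on bounded potentials in the plane \cite{Car}. In $\R^n$, $n\ge3$, Jerison and Kenig \cite{JK} reached the scale invariant class $L^{n/2}_{\rm loc}$, which is optimal among Lebesgue spaces. Their proof rests on an inequality with power weights between the two Sobolev exponents. Jerison \cite{J} later derived this inequality from bounds for spherical harmonics, and Koch and Tataru \cite{KT1} treated variable coefficients.

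Sub-elliptic operators may lose unique continuation even under smooth perturbations, as Bahouri \cite{Bah} showed. Positive results are available for the Grushin operator
\[
\Delta_\alpha=\Delta_x+|x|^{2\alpha}\Delta_y,\qquad (x,y)\in\R^n\times\R^m,\quad \alpha>0,
\]
which degenerates on $\{0\}\times\R^m$. Its homogeneous dimension is $Q=n+(\alpha+1)m$, so the analogue of the Jerison--Kenig class is $L^{Q/2}_{\rm loc}$.

Garofalo \cite{Ga} proved strong unique continuation at degenerate points for potentials dominated by a weight that vanishes at $x=0$. Garofalo and Shen \cite{GS} removed this weight when $\alpha=m=1$ and allowed $V\in L^r_{\rm loc}$ for large enough $r$. The work closest to ours is that of De Bie and Lian \cite{DL}, who extended their method to integer $\alpha$ and to most pairs $(n,m)$. When $n\ge4$ and $m\ge2$, for example, they need $r>(\alpha+1)(n+m-2)+1$.

A parallel line of work concerns pointwise bounds in terms of the gauge norm $\rho$. Banerjee and Mallick \cite{BMal} treated Hardy potentials when $\alpha=m=1$, and the general case is listed as open in \cite{BMan}. Recently Banerjee and Garofalo \cite{BG} handled $|V|\le C\rho^{-2+\varepsilon}$ for $n\ge3$ and $0<\alpha\le1$, also with variable coefficients. Abatangelo, Ferrero and Luzzini \cite{AFL} reached every exponent above $Q/2$ for potentials that also have one derivative in $L^r$. To our knowledge, the class $L^{Q/2}_{\rm loc}$ has not been reached for any $\alpha>0$.

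In this paper we prove the scale invariant inequality
\begin{equation}\label{intro}
\|\rho^{-\tau}u\|_{L^{2Q/(Q-2)}}\le C\,\|\rho^{-\tau}\Delta_\alpha u\|_{L^{2Q/(Q+2)}},\qquad u\in C_0^\infty(\R^{n+m}\setminus\{0\}).
\end{equation}
It holds for all $n,m\ge1$ and $\alpha>0$, uniformly for large $\tau$ such that $\tau-(Q-2)/2$ keeps away from the degrees of the homogeneous Grushin-harmonics (Theorem \ref{carleman}). Concerning strong unique continuation we show the following.
\begin{itemize}
\item For every $\alpha>0$, it holds for $V\in L^r_{\rm loc}$ with $r>Q/2$, and it fails for $r<Q/2$ (Theorem \ref{sucp} and Remark \ref{sharp}).
\item If $\alpha$ is rational or a Liouville number, or if $n=1$, it holds whenever $|V|\le V_1+C_0\rho^{-2}$ with $V_1\in L^{Q/2}_{\rm loc}$ and $C_0$ arbitrary (Theorem \ref{sucp}).
\item For every other $\alpha$, it fails for some complex $V\in L^{Q/2}$ as soon as $m\ge2$ and $n$ is large (Theorem \ref{counter}).
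\end{itemize}
In particular, the optimal Lebesgue class is attained for all the higher step operators studied in \cite{DL}; see Table \ref{table}.

\begin{table}[ht]
\centering
\caption{Exponents $r$ admissible for $V\in L^r_{\rm loc}$}\label{table}
\begin{tabular}{ccccc}
\toprule
$m$&$n$&$\alpha$&De Bie and Lian \cite{DL}&This paper\\
\midrule
$1$&$\ge2$&$1$&$r>n$&$r\ge(n+2)/2$\\
$1$&$2,3$&$\mathbb N_{\ge2}$&$r>(3\alpha+5)/2$&$r\ge(n+\alpha+1)/2$\\
$1$&$\ge4$&$\mathbb N_{\ge2}$&$r>1+(n-1)(\alpha+1)/2$&$r\ge(n+\alpha+1)/2$\\
$\ge2$&$\ge4$&$\mathbb N$&$r>(\alpha+1)(n+m-2)+1$&$r\ge Q/2$\\
\midrule
\multicolumn{4}{l}{all $n,m$; $\alpha$ rational or Liouville}&$r\ge Q/2$\\
\multicolumn{4}{l}{all $n,m$; all $\alpha>0$}&$r>Q/2$\\
\bottomrule
\end{tabular}
\end{table}

The proofs have three main ingredients.

{\rm (I)} {\bf An oscillator in place of the Grushin-harmonic projector.} The method of \cite{J,GS,DL} estimates projectors on the gauge sphere, where $x$ and $y$ are coupled. We regard $u$ as a stationary solution of a heat equation and pass to self-similar variables. This follows the use of the Hermite operator in parabolic Carleman estimates \cite{E,EV,KT2,JLR}. The resulting oscillator is the sum of a Hermite operator in $y$ and a Laguerre operator of Ben Sa\"id, Kobayashi and {\O}rsted \cite{BKO} in $x$. Its propagator factors, and the degenerate weight involves only $x$.

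{\rm (II)} {\bf Summation over shells in $x$.} At the critical exponents the propagator decays like $|t|^{-1}$, which just fails to be integrable. Between two dyadic shells in $|x|$ it gains a power away from a single time scale. A dyadic argument in the spirit of Keel and Tao \cite{KeT} turns this gain into the endpoint estimate.

{\rm (III)} {\bf A chain of harmonics with close degrees.} Counterexamples that pass through harmonics of increasing degree go back to Meshkov \cite{Me} and Wolff \cite{Wo}. When $\alpha$ is Diophantine, we find Grushin-harmonics of nearly equal degree that concentrate near the same two-dimensional torus. A potential supported in thin tubes moves a solution from one to the next at a summable cost in $L^{Q/2}$.

Section \ref{s2} fixes notation and introduces the oscillator, and Section \ref{s3} contains the estimates for it. The Carleman inequalities and the positive results are proved in Section \ref{s4}. Section \ref{s5} constructs the counterexample. We close with the cases that remain open.

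\section{Preliminaries}\label{s2}

\subsection{Grushin operator}
Throughout, $n,m\ge1$, $\alpha>0$ is real, $z=(x,y)$, and
\[
a=\alpha+1,\qquad Q=n+am,\qquad p=\frac{2Q}{Q+2},\qquad q=\frac{2Q}{Q-2}.
\]
Thus $Q>2$ and $1/p-1/2=1/2-1/q=1/Q$. Functions are complex valued, $\|\cdot\|_r$ is the $L^r$ norm for Lebesgue measure, and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. In Sections \ref{s2}--\ref{s4}, the constants $c,C>0$ depend only on $n,m,\alpha$ unless we say otherwise.

The operator $\Delta_\alpha$ has degree two for the dilations $\delta_\lambda(x,y)=(\lambda x,\lambda^ay)$, whose generator is $\mathbb E=x\cdot\nabla_x+a\,y\cdot\nabla_y$. Put $\nabla_\alpha=(\nabla_x,|x|^\alpha\nabla_y)$. We write $u\in W^{1,2}_{\alpha,\rm loc}$ if $u$ and $\nabla_\alpha u$ belong to $L^2_{\rm loc}$. Smooth functions are dense in this space, as one sees by mollifying first in $y$ and then in $x$. We use the Sobolev inequality \cite{FGW,Mo}
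\begin{equation}\label{sob}
\|u\|_q\le C\|\nabla_\alpha u\|_2,\qquad u\in C_0^\infty(\R^{n+m}).
\end{equation}

\subsection{Polar coordinates}
The gauge norm and the angle function are
\[
\rho=\left(|x|^{2a}+a^2|y|^2\right)^{1/(2a)},\qquad \psi=(|x|/\rho)^{2\alpha}\le1 .
\]
Let $B_R=\{\rho<R\}$ and $\Omega=\{\rho=1\}$. Write $z=\delta_{e^t}\omega$ with $t=\log\rho$ and $\omega\in\Omega$. There is a finite measure ${\rm d}\omega$ on $\Omega$ such that
\[
{\rm d}\nu:=\rho^{-Q}\dd z={\rm d}t\dd\omega .
\]
We set ${\rm d}\Omega=\psi\dd\omega$. If $\Delta_\alpha Y=0$ and $Y$ is homogeneous of degree $\lambda$, the identities of \cite{Ga} give
\begin{equation}\label{radial}
\Delta_\alpha\bigl(U(t)Y\bigr)=\rho^{-2}\psi\,\bigl(U''+(2\lambda+Q-2)U'\bigr)\,Y .
\end{equation}

\subsection{The Grushin oscillator}
Let $\omega_1=x/|x|$ and
\[
X=\frac{|x|^a}{a},\qquad \mu=\frac{n-2}{2a}>-\frac12,\qquad \mu_\ell=\mu+\frac\ell a .
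\]
Then $|x|^{2\alpha}\dd x=cX^{2\mu+1}\dd X\dd\omega_1$ and
\[
|x|^{-2\alpha}\Delta_x=\partial_X^2+\frac{2\mu+1}{X}\partial_X+\frac1{a^2X^2}\Delta_{\mathbb S^{n-1}} .
\]
On $\Hs=L^2(\R^{n+m},|x|^{2\alpha}\dd z)$ consider
\[
\N=\frac a2\left(-|x|^{-2\alpha}\Delta_x+X^2-\Delta_y+|y|^2-2\mu-2-m\right).
\]
Let $Y_\ell$ denote spherical harmonics of degree $\ell$, where $\ell\in\{0,1\}$ if $n=1$. Let $L_k^{\mu_\ell}$ be the Laguerre polynomials and $h_{\mathbf j}$ the Hermite functions on $\R^m$. After normalization, the functions
\[
\Phi=|x|^\ell Y_\ell(\omega_1)\,L_k^{\mu_\ell}(X^2)\,e^{-X^2/2}\,h_{\mathbf j}(y)
\]
form an orthonormal basis of $\Hs$. They are $C^2$, decay rapidly, and satisfy $\N\Phi=\lambda_\Phi\Phi$ with $\lambda_\Phi=\ell+a(2k+|\mathbf j|)$. This basis defines $\N$ as a self-adjoint operator, with spectrum
\[
\Sigma=\{\ell+ak:\ \ell,k\in\mathbb N_0,\ \text{with $\ell\le1$ if $n=1$}\}.
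\]
For the ground state $\Phi_0=\exp(-\rho^{2a}/(2a^2))$, direct computation gives
\begin{equation}\label{conj}
\N(\Phi_0w)=\Phi_0\left(\mathbb Ew-\tfrac a2|x|^{-2\alpha}\Delta_\alpha w\right).
\end{equation}

Put $t_0=\pi/(2a)$ and let $0<|t|\le t_0$. Then $e^{it\N}$ is the tensor product of a unitary operator in $y$ and a unitary operator in $x$. By Mehler's formula, the kernel of the first has modulus $c|\sin at|^{-m/2}$. By the Hille--Hardy formula (see \cite[Section 4]{BKO}), the kernel of the second, with respect to $|x|^{2\alpha}\dd x$, has modulus
\begin{equation}\label{kernel}
c\,|\sin at|^{-1-\mu}\left|\mathcal K\left(\frac{XX'}{|\sin at|},\gamma\right)\right|,
\end{equation}
where $\gamma\in[0,\pi]$ is the angle between $x$ and $x'$, and
\[
\mathcal K(\zeta,\gamma)=\zeta^{-\mu}\sum_\ell e^{-i\pi\mu_\ell/2}J_{\mu_\ell}(\zeta)\,Z_\ell(\cos\gamma).
\]
Here $Z_\ell$ is the reproducing kernel of the spherical harmonics of degree $\ell$.

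\section{Bounds for the Grushin oscillator}\label{s3}

\subsection{Pointwise estimates}
Bounds like the next one, without the logarithm, are due to Taira and Tamori \cite{TT}, Jia and Zhang \cite{JZ} and Taira \cite{Ta}. The logarithm is harmless for us and permits a short proof.

\begin{lemma}\label{point}
For $\zeta>0$ and $\gamma\in[0,\pi]$,
\[
|\mathcal K(\zeta,\gamma)|\le C(1+\zeta)^{\frac{(n-2)\alpha}{2a}}\log(2+\zeta).
\]
\end{lemma}

\begin{proof}
For $\zeta\le2$, use $|J_{\mu_\ell}(\zeta)|\le(\zeta/2)^{\mu_\ell}/\Gamma(\mu_\ell+1)$ and $|Z_\ell|\le C(1+\ell)^n$. For $n=1$ and $\zeta\ge2$, the sum has two terms, each $O(\zeta^{-1/2})$. Assume now that $n\ge2$ and $\zeta\ge2$. We must bound the sum over $\ell$ by $C\zeta^{n/2-1}\log\zeta$.

Write $w=u+iv$ and let $\varepsilon_0=\frac\pi2\min(1,\alpha)$. The contour $\mathcal C$ comes from $+\infty$ along $v=-\varepsilon_0$, follows the arc
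\[
u=(\zeta|v|+\sqrt\zeta)^{-1},\qquad -\varepsilon_0\le v\le\pi+\varepsilon_0,
\]
and returns to $+\infty$ along $v=\pi+\varepsilon_0$. The arc has slope $|{\rm d}u/{\rm d}v|\le1$, and everywhere on $\mathcal C$ we have $u\ge c/\zeta$ and $|w|u\ge c/\zeta$. Schl\"afli's integral \cite[\S6.2]{Wa}, translated by $i\pi/2$, reads
\[
e^{-i\pi\mu_\ell/2}J_{\mu_\ell}(\zeta)=\frac1{2\pi i}\int_{\mathcal C}e^{-i\zeta\cosh w-\mu_\ell w}\dd w .
\]
The factor $|e^{-i\zeta\cosh w}|=e^{\zeta\sinh u\sin v}$ is at most $C$ on the arc and at most $e^{-c\zeta u}$ on the two rays.

By the formula for the Poisson kernel, $\mathcal P(w)=\sum_\ell e^{-\mu_\ell w}Z_\ell(\cos\gamma)$ satisfies
\[
|\mathcal P(w)|=c\,\left|\sinh\frac wa\right|\,\left|\sinh\frac{w+ia\gamma}{2a}\,\sinh\frac{w-ia\gamma}{2a}\right|^{-n/2},\qquad u>0 .
\]
This is bounded for $u\ge1$. On $\mathcal C$ we have $|v|/a\le\pi-c$, because $\alpha>0$. The last two hyperbolic sines therefore have modulus at least $c|w\pm ia\gamma|$. One of the numbers $|w\pm ia\gamma|$ is at least $|w|$, and the other is comparable to $u+\bigl||v|-a\gamma\bigr|$. Hence, for $w\in\mathcal C$ with $u\le1$,
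\[
|\mathcal P(w)|\le\frac{C(|w|u)^{1-n/2}}{u+\bigl||v|-a\gamma\bigr|}\le\frac{C\zeta^{n/2-1}}{\zeta^{-1}+\bigl||v|-a\gamma\bigr|}.
\]
The arc contributes $O(\zeta^{n/2-1}\log\zeta)$ and the rays contribute $O(\zeta^{n/2-1})$.
\end{proof}

\subsection{$L^p-L^q$ estimates}
For $j\in\mathbb Z$, let $E_j$ be multiplication by the indicator of $\{2^j\le X<2^{j+1}\}$. Put $\iota f=|x|^{-2\alpha}f$, so that $\langle h,\iota f\rangle_\Hs=\int h\bar f\dd z$. Operators involving $\iota$ are first defined on bounded functions with compact support in $\{x\ne0\}$, and are then extended by continuity. If $B$ is bounded and self-adjoint on $\Hs$, the maps $B\iota:L^p\to\Hs$ and $B:\Hs\to L^q$ are adjoint to each other.

\begin{lemma}\label{disp}
There is $\beta>0$ such that, for $j,k\in\mathbb Z$ and $0<|t|\le t_0$,
\[
\|E_je^{it\N}\iota E_k\|_{L^p\to L^q}\le\frac C{|t|}\min\left(\frac{2^{j+k}}{|t|},\frac{|t|}{2^{j+k}}\right)^{\beta}.
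\]
\end{lemma}

\begin{proof}
Call the operator $S$ and put $\zeta=2^{j+k}/|t|$. Since $1+\mu+m/2=(Q+2\alpha)/(2a)$, formula \eqref{kernel} and Lemma \ref{point} give
\[
\|S\|_{L^1\to L^\infty}\le C|t|^{-\frac{Q+2\alpha}{2a}}(1+\zeta)^{\frac{(n-2)\alpha}{2a}}\log(2+\zeta).
\]
On $\Hs$, the norm of $E_je^{it\N}E_k$ is at most $1$. For $\zeta\le1$ it is also at most $C\zeta^{1+\mu}$, by the Hilbert--Schmidt bound for the factor acting in $x$. Passing to Lebesgue measure costs a factor $C2^{-(j+k)\alpha/a}$. As $1+\mu-\alpha/a=n/(2a)$, we obtain
\[
\|S\|_{L^2\to L^2}\le C|t|^{-\alpha/a}\min\bigl(\zeta^{-\alpha/a},\zeta^{n/(2a)}\bigr).
\]
Apply the Riesz--Thorin theorem with weights $2/Q$ and $1-2/Q$. The power of $|t|^{-1}$ is
\[
\frac2Q\cdot\frac{Q+2\alpha}{2a}+\left(1-\frac2Q\right)\frac\alpha a=1 .
\]
For $\zeta\le1$ the power of $\zeta$ is $(1-2/Q)n/(2a)>0$. For $\zeta\ge1$ it is, apart from the logarithm,
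\[
\frac{(n-2)\alpha}{aQ}-\frac{(Q-2)\alpha}{aQ}=-\frac{\alpha m}Q<0 .\qedhere
\]
\end{proof}

Fix a Schwartz function $\varphi\ge0$ such that $\varphi\ge1$ on $[-1,1]$ and $\hat\varphi$ is supported in $\{|t|\le\min(1,t_0)\}$.

\begin{lemma}\label{local}
For $0<T\le t_0$, $s\in\R$ and $j\in\mathbb Z$,
\[
\bigl\|\langle T(\N-s)\rangle^{-1}\iota E_jf\bigr\|_\Hs^2\le CT^{-1}\min(1,4^{-j}T)^\beta\,\|f\|_p^2 .
\]
\end{lemma}

\begin{proof}
For every $\lambda\in\R$, Fourier inversion and Lemma \ref{disp} give
\begin{align*}
\bigl\|\one_{\{T|\N-\lambda|\le1\}}\,\iota E_jf\bigr\|_\Hs^2
&\le\bigl\langle\varphi(T(\N-\lambda))\,\iota E_jf,\iota E_jf\bigr\rangle_\Hs\\
&\le\frac CT\int_0^T\min\left(\frac{4^j}t,\frac t{4^j}\right)^\beta\frac{{\rm d}t}t\;\|f\|_p^2 .
\end{align*}
The integral is at most $C\min(1,4^{-j}T)^\beta$. Take $\lambda=s+l/T$, multiply by $\langle l\rangle^{-2}$, and sum over $l\in\mathbb Z$.
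\end{proof}

We now add a variable $\sigma\in\R$, with dual variable $\eta$ and $D=-i\partial_\sigma$. We abbreviate $L^{r}(\R_\sigma;L^{r_1}(\R^{n+m}))$ to $L^rL^{r_1}$.

\begin{lemma}\label{short}
Let $b$ be smooth on $[0,\infty)$ and vanish on $[t_0,\infty)$. For $s\in\R$, the operators
\[
S^\pm=\int_0^\infty b(t)\,e^{-t|D|}\,e^{\pm it(\N-s)}\,\iota\dd t
\]
map $L^2L^p$ to $L^2L^q$, with a bound that depends on $b$ but not on $s$. With the factor $e^{-t|D|}$ omitted, they map $L^p$ to $L^q$ with the same bound.
\end{lemma}

\begin{proof}
Use a smooth dyadic partition of unity to write $S^\pm=\sum_TS_T$. Here $T=2^{-l}t_0$ with $l\ge0$, and $S_T$ involves only $T/2\le t\le2T$. We bound $E_jS_TE_k$ in two ways.

The operator $e^{-t|D|}$ is convolution with a probability density. Hence Lemma \ref{disp} gives
\begin{equation}\label{first}
\|E_jS_TE_k\|_{L^2L^p\to L^2L^q}\le C\,(2^{j+k}/T)^\beta .
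\end{equation}
Next, $S_T=m_T(D,\N-s)\iota$, and two integrations by parts show that $|m_T(\eta,\xi)|\le CT\langle T\xi\rangle^{-2}$. So $m_T(D,\N-s)$ factors as
\[
\langle T(\N-s)\rangle^{-1}\,M\,\langle T(\N-s)\rangle^{-1},
\]
where $M$ has norm at most $CT$ on $L^2(\R;\Hs)$. Lemma \ref{local} and its adjoint give
\begin{equation}\label{second}
\|E_jS_TE_k\|_{L^2L^p\to L^2L^q}\le C\,\bigl(4^{-\max(j,k)}T\bigr)^{\beta/2}.
\end{equation}

Use \eqref{second} when $T\le4^{\max(j,k)}2^{-2|j-k|/3}$, and \eqref{first} otherwise. Both sums over $T$ are geometric, so $E_jS^\pm E_k$ has norm at most $C2^{-\beta|j-k|/3}$. Since $p\le2\le q$, Schur's test yields
\[
\|S^\pm F\|_{L^2L^q}^2\le\sum_j\|E_jS^\pm F\|^2_{L^2L^q}\le C\sum_k\|E_kF\|^2_{L^2L^p}\le C\|F\|^2_{L^2L^p}.
\]
The same argument applies without the variable $\sigma$.
\end{proof}

\begin{corollary}\label{cluster}
Uniformly in $s\in\R$,
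\[
\|\langle\N-s\rangle^{-1}\iota f\|_\Hs\le C\|f\|_p,\qquad \|\langle\N-s\rangle^{-1}h\|_q\le C\|h\|_\Hs .
\]
\end{corollary}

\begin{proof}
The operator $\varphi(\N-\lambda)\iota$ is a sum of two operators covered by the last assertion of Lemma \ref{short}. It therefore maps $L^p$ to $L^q$ uniformly in $\lambda$. The first bound now follows as in Lemma \ref{local}, and the second is its adjoint.
\end{proof}

\subsection{The evolution equation}
We turn to the equation
\begin{equation}\label{evol}
(\partial_\sigma+s-\N)v=\iota F .
\end{equation}
It means that $v_\Phi'+(s-\lambda_\Phi)v_\Phi=F_\Phi$ for every basis function $\Phi$, where $v_\Phi=\langle v,\Phi\rangle_\Hs$ and $F_\Phi=\int F\bar\Phi\dd z$. Fix $\Lambda\in C_0^\infty(\R)$ with $0\le\Lambda\le1$ and $\Lambda=1$ on $[-1,1]$.

\begin{theorem}\label{evolthm}
Let $s\notin\Sigma$, and suppose that $v\in L^2(\R;\Hs)$ and $F\in L^2L^p$ satisfy \eqref{evol}. Put $v^\flat=\Lambda(D)\one_{\{|\N-s|\le1\}}v$. Then
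\begin{align}
\|v-v^\flat\|_{L^2L^q}&\le C\|F\|_{L^2L^p},\label{e1}\\
\|v^\flat\|_{L^2L^q}&\le C\dist(s,\Sigma)^{-1}\|\Lambda(D)F\|_{L^2L^p},\label{e2}\\
\|v^\flat\|_{L^\infty L^q}&\le C\|F\|_{L^1L^p}.\label{e3}
\end{align}
\end{theorem}

\begin{proof}
The function $v$ is obtained from $\iota F$ by the multiplier $(i\eta-\xi)^{-1}$, where $\xi$ stands for $\N-s$. By Corollary \ref{cluster}, the map $F\mapsto v$ is continuous from $L^2L^p$ to $L^2(\R;\Hs)$. It thus suffices to prove \eqref{e1} for a dense set of $F$.

Choose $b\in C_0^\infty(-t_0,t_0)$ equal to $1$ near $0$. For $\pm\eta>0$, put $\zeta=|\eta|\pm i\xi$. Integration by parts gives $(i\eta-\xi)^{-1}=\mp i/\zeta=m_0+m_1$, where
\[
m_0=\mp i\int_0^\infty b(t)e^{-t\zeta}\dd t,\qquad m_1=\pm\frac i\zeta\int_0^\infty b'(t)e^{-t\zeta}\dd t .
\]
The projections $\one_{\{\pm D>0\}}$ are bounded on $L^2L^p$, by the vector-valued M.~Riesz theorem \cite{BCP}. So Lemma \ref{short} shows that $m_0(D,\N-s)\iota$ maps $L^2L^p$ to $L^2L^q$.

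Let $\varpi=\Lambda(\eta)\one_{\{|\xi|\le1\}}$. The multiplier that produces $v-v^\flat$ is
\[
m_0+\bigl[(1-\varpi)m_1-\varpi m_0\bigr].
\]
Since $|m_0|\le C$ and $|m_1|\le C|\zeta|^{-1}\langle\xi\rangle^{-2}$, the bracket is $O(\langle\xi\rangle^{-2})$. Plancherel's theorem and the two bounds of Corollary \ref{cluster} control it, which proves \eqref{e1}. The same two tools give \eqref{e2}, because $|i\eta-\xi|\ge\dist(s,\Sigma)$ on the spectrum.

Finally, $v_\Phi$ is the convolution of $F_\Phi$ with a one-sided decaying exponential of modulus at most $1$. By Minkowski's inequality and Corollary \ref{cluster},
\[
\sup_\sigma\bigl\|\one_{\{|\N-s|\le1\}}v(\sigma)\bigr\|_\Hs\le C\|F\|_{L^1L^p}.
\]
The operator $\Lambda(D)$ has an integrable kernel, so one more use of the corollary gives \eqref{e3}.
\end{proof}

\section{Carleman estimates and unique continuation}\label{s4}

\subsection{Carleman inequalities}
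For $s\ge1$ with $s\notin\Sigma$, put
\[
K_s=1+\frac{s^{-1/(2Q)}}{\dist(s,\Sigma)} .
\]
For $l\in\mathbb Z$, let $S_l=\{l\le\log\rho<l+1\}$.

\begin{theorem}\label{carleman}
Let $n,m\ge1$, $\alpha>0$, $s\ge1$ and $s\notin\Sigma$. Suppose that $u\in L^2$ has compact support in $\R^{n+m}\setminus\{0\}$ and that $\Delta_\alpha u\in L^p$. Put
\[
g=\rho^{-s}u,\qquad f=\rho^{2-s}\Delta_\alpha u .
\]
Then, for every decomposition $f=f_1+f_2$,
\begin{equation}\label{C1}
\|g\|_{L^q(\nu)}+s^{1/(2Q)}\|g\|_{L^2(\nu)}\le CK_s\left(\|f_1\|_{L^p(\nu)}+\|f_2\|_{L^2(\nu)}\right).
\end{equation}
Moreover, with no dependence on $\dist(s,\Sigma)$,
\begin{equation}\label{C2}
\sup_l\|g\|_{L^q(S_l,\nu)}\le C\sum_l\|f\|_{L^p(S_l,\nu)} .
\end{equation}
\end{theorem}

\begin{proof}
{\rm (I)} \emph{Self-similar variables.} Define
\begin{align*}
v(\sigma,z)&=e^{-s\sigma}\,\Phi_0(z)\,u(\delta_{e^\sigma}z),\\
F(\sigma,z)&=\tfrac a2e^{(2-s)\sigma}\,\Phi_0(z)\,(\Delta_\alpha u)(\delta_{e^\sigma}z).
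\end{align*}
The norms $\|v(\sigma)\|_\Hs$ and $\|F(\sigma)\|_p$ decay exponentially as $|\sigma|\to\infty$. For smooth $u$, identity \eqref{conj} and integration by parts give \eqref{evol}. The general case follows by mollifying $u$, since the functions $\Phi_0\Phi$ are $C^2$.

Regard $g$ and $f$ as functions of $(t,\omega)$, and let $\tau=s+Q/q=s-2+Q/p$. Then $\|v(\sigma)\|_q$ is the $L^q(\nu)$ norm of
\[
\exp\bigl(\tau t-e^{2at}/(2a^2)\bigr)\,g(t+\sigma,\omega).
\]
Likewise $\frac2a\|F(\sigma)\|_p$ is the $L^p(\nu)$ norm of the same expression with $f$ in place of $g$. The weight is largest where $e^{2at}=a\tau$. Divide $v$ and $F$ by its maximum and translate $\sigma$. This preserves \eqref{evol} and gives
\begin{equation}\label{norms}
\|v(\sigma)\|_q=\|W(t-\sigma)g\|_{L^q(\nu)},\qquad \|F(\sigma)\|_p=\tfrac a2\|W(t-\sigma)f\|_{L^p(\nu)},
\end{equation}
where
\[
W(t)=\exp\left(\tau\Bigl(t-\frac{e^{2at}-1}{2a}\Bigr)\right).
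\]
In the second identity, replacing $F$ by $\Lambda(D)F$ amounts to replacing $f$ by $\Lambda(D_t)f$.

{\rm (II)} \emph{Thin shells.} Let $h=1/\lceil\sqrt s\,\rceil$, so that $\tau h^2$ is comparable to $1$. The quantity $(e^{2at}-1)/(2a)-t$ is at least $c\min(t^2,|t|)$, and it is at most $Ct^2$ for $|t|\le1$. Hence
\[
W(t)\ge c\quad(|t|\le h),\qquad W(t)\le Ce^{-c|t|/h}\quad(t\in\R).
\]
Let $I_j=[jh,(j+1)h)$ and $A_j=I_j\times\Omega$. For $\sigma\in I_j$, the identities \eqref{norms} imply
\begin{equation}\label{thin}
\|g\|_{L^q(A_j,\nu)}\le C\|v(\sigma)\|_q,\qquad \|F(\sigma)\|_p\le C\sum_ke^{-c|j-k|}\|f\|_{L^p(A_k,\nu)} .
\end{equation}
Write $[g]_r^2=\sum_j\|g\|^2_{L^r(A_j,\nu)}$. Integrating \eqref{thin} in $\sigma$ and using \eqref{e1} and \eqref{e2}, we get
\begin{equation}\label{bracket}
[g]_q\le C[f]_p+C\dist(s,\Sigma)^{-1}[\Lambda(D_t)f]_p .
\end{equation}

{\rm (III)} \emph{Proof of \eqref{C1}.} We have $p\le2\le q$ and $\nu(A_j)=ch$. By H\"older's inequality,
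\[
\|g\|_{L^q(\nu)}+h^{-1/Q}\|g\|_{L^2(\nu)}\le C[g]_q,\qquad [f]_p\le\|f_1\|_{L^p(\nu)}+C\|f_2\|_{L^2(\nu)} .
\]
Let $k(t)=\|f(t,\cdot)\|_{L^p({\rm d}\omega)}$ and $k^*=\langle\cdot\rangle^{-2}*k$. The kernel of $\Lambda(D_t)$ is $O(\langle t\rangle^{-2})$, and $k^*$ varies by at most a constant factor on each $I_j$. Therefore
\[
[\Lambda(D_t)f]_p\le Ch^{1/p-1/2}\|k^*\|_{L^2(\R)}\le Ch^{1/Q}\left(\|f_1\|_{L^p(\nu)}+\|f_2\|_{L^2(\nu)}\right),
\]
where the last step is Young's inequality. Inserting these bounds in \eqref{bracket} proves \eqref{C1}.

{\rm (IV)} \emph{Proof of \eqref{C2}.} Each $S_l$ is a union of $1/h$ of the shells $A_j$. By \eqref{thin}, \eqref{e1} and \eqref{e3},
\[
h^{1/2}\|g\|_{L^q(S_l,\nu)}\le C\|v\|_{L^2([l,l+1];L^q)}\le C\|F\|_{L^2L^p}+C\|F\|_{L^1L^p}.
\]
The first term on the right is at most $Ch^{1/2}\|f\|_{L^p(\nu)}$. By \eqref{thin} and the Cauchy--Schwarz inequality, the second is at most
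\[
Ch\sum_j\|f\|_{L^p(A_j,\nu)}\le Ch^{1/2}\sum_l\|f\|_{L^p(S_l,\nu)} .\qedhere
\]
\end{proof}

\begin{remark}
Taking $f_2=0$ in \eqref{C1} gives \eqref{intro}, with $\tau=s+(Q-2)/2$ and constant $CK_s$. Since $L^{p_1}\subset L^p+L^2$ and $L^2\cap L^q\subset L^{q_1}$, we also obtain
\[
\|\rho^{-s}u\|_{L^{q_1}(\nu)}\le CK_s\|\rho^{2-s}\Delta_\alpha u\|_{L^{p_1}(\nu)},\qquad p\le p_1\le2\le q_1\le q .
\]
This contains the inequalities of \cite[Section 5]{DL} and removes their weights $\psi^{\pm\varepsilon}$. Concentrating $u$ at a point $(0,y_0)$ with $y_0\ne0$ shows that $1/p_1-1/q_1\le2/Q$ is necessary.
\end{remark}

To use \eqref{C1} we need large values of $s$ for which $K_s$ stays bounded. Consider the condition
\begin{equation}\label{gap}
n=1,\qquad\text{or}\qquad \dist(j\alpha,\mathbb Z)\le j^{-2Q}\ \text{ for infinitely many }j\in\mathbb N .
\end{equation}
Rational numbers and Liouville numbers satisfy it for all $n$ and $m$.

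\begin{lemma}\label{goods}
If \eqref{gap} holds, then $K_s$ is bounded along a sequence $s\to\infty$.
\end{lemma}

\begin{proof}
If $n=1$, then $\Sigma$ consists of two arithmetic progressions with the same difference, and the claim is clear. Otherwise, take a large $j$ as in \eqref{gap} and choose $s\in(\mathbb Z+\frac12)/j$ with $|s-j^{2Q}/8|\le1$. If $\ell+ak\le s+1$, then $k\le j^{2Q}/4$. So $\ell+ak$ lies within $kj^{-2Q-1}\le1/(4j)$ of $\mathbb Z/j$. Consequently $\dist(s,\Sigma)\ge1/(4j)\ge cs^{-1/(2Q)}$.
\end{proof}

\subsection{The strong unique continuation property}
Since $\Delta_\alpha$ commutes with translations in $y$, it is enough to consider the origin.

\begin{definition}
A function $u$ vanishes to infinite order at the origin if $\int_{B_\varepsilon}|u|^2\dd z=O(\varepsilon^N)$ as $\varepsilon\to0$, for every $N>0$.
\end{definition}

\begin{theorem}\label{sucp}
Let $n,m\ge1$ and $\alpha>0$. Let $u\in W^{1,2}_{\alpha,\rm loc}(B_R)$ satisfy $\Delta_\alpha u\in L^1_{\rm loc}(B_R)$ and
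\[
|\Delta_\alpha u|\le|Vu|\quad\text{a.e. in }B_R .
\]
Assume one of the following:
\begin{enumerate}
\item $V\in L^r_{\rm loc}(B_R)$ for some $r>Q/2$;
\item condition \eqref{gap} holds, and $|V|\le V_1+C_0\rho^{-2}$ for some $V_1\in L^{Q/2}_{\rm loc}(B_R)$ and $C_0\ge0$.
\end{enumerate}
If $u$ vanishes to infinite order at the origin, then $u\equiv0$ in $B_R$.
\end{theorem}

\begin{proof}
In case (1) we may assume $r<\infty$, and we put $V_1=|V|$ and $C_0=0$. By \eqref{sob}, $u\in L^q_{\rm loc}$, so $\Delta_\alpha u\in L^p_{\rm loc}(B_R\setminus\{0\})$.

{\rm (I)} Let $\chi=\chi(\rho)$ equal $1$ on $\{\varepsilon\le\rho\le2\varepsilon\}$ and be supported in $\{\varepsilon/2\le\rho\le4\varepsilon\}$, with $|\nabla_\alpha\chi|\le C/\varepsilon$. Testing the equation with $\chi^2\bar u$ gives
\[
\|\nabla_\alpha(\chi u)\|_2^2\le C(1+C_0)\varepsilon^{-2}\|u\|^2_{L^2(B_{4\varepsilon})}+\|V_1\|_{L^{Q/2}(B_{4\varepsilon})}\|\chi u\|_q^2 .
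\]
For small $\varepsilon$, the last term is absorbed by means of \eqref{sob}. Hence the $L^q$ norm of $u$ and the $L^2$ norm of $\nabla_\alpha u$ on $\{\varepsilon\le\rho\le2\varepsilon\}$ are $O(\varepsilon^N)$ for every $N$.

Now let $\chi=\chi(\rho)$ be a cutoff supported in $B_R$ and equal to $1$ near the origin. Cut $\chi u$ off at $\rho\sim\varepsilon$ and let $\varepsilon\to0$. The bounds just proved show that the error terms disappear. So \eqref{C1} and \eqref{C2} hold for $\chi u$, and their left sides are finite.

{\rm (II)} Let $R_1\ge0$ be the largest radius such that $u=0$ in $B_{R_1}$, and suppose $R_1<R$. Take $R_2\in(R_1,R)$, let $O=\{R_1<\rho<R_2\}$, and choose $\chi=1$ on $B_{R_2}$. Put $g=\rho^{-s}\chi u$ and $f=\rho^{2-s}\Delta_\alpha(\chi u)$. Then
\[
|f|\le\one_O\,\rho^2V_1|g|+C_0|g|+f_3 ,
\]
where $f_3$ is supported in a fixed compact shell and $\|f_3\|_{L^p(\nu)}\le C'R_2^{-s}$, with $C'$ independent of $s$. Note also that $\|\rho^2V_1\|_{L^{Q/2}(O,\nu)}=\|V_1\|_{L^{Q/2}(O)}$.

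In case (2), let $s$ run through the sequence of Lemma \ref{goods}. By \eqref{C1},
\begin{align*}
&\|g\|_{L^q(\nu)}+s^{1/(2Q)}\|g\|_{L^2(\nu)}\\
&\qquad\le C\left(\|V_1\|_{L^{Q/2}(O)}\|g\|_{L^q(\nu)}+C_0\|g\|_{L^2(\nu)}+C'R_2^{-s}\right).
\end{align*}
The first two terms on the right are absorbed when $R_2$ is close to $R_1$ and $s$ is large.

In case (1), H\"older's inequality gives
\[
\sum_l\|V\|_{L^{Q/2}(O\cap S_l)}\le C\|V\|_{L^r(O)}\sum_{l\le\log R_2}e^{l(2-Q/r)} .
\]
The right side tends to $0$ as $R_2\downarrow R_1$. The term containing $V$ can therefore be absorbed in \eqref{C2}, for every $s\ge1$ outside $\Sigma$.

In both cases $\|(R_2/\rho)^su\|_{L^q(O\cap S_l,\nu)}$ stays bounded along a sequence $s\to\infty$, for each $l$. Thus $u=0$ in $O$, which contradicts the choice of $R_1$.
\end{proof}

\begin{remark}\label{sharp}
The function $u=\exp(-\rho^{-\varepsilon})$ vanishes to infinite order at the origin. By \eqref{radial}, it satisfies $|\Delta_\alpha u|\le C_\varepsilon\rho^{-2-2\varepsilon}|u|$ in $B_1$. Given $r<Q/2$, this potential lies in $L^r(B_1)$ for small $\varepsilon$. So the exponent $Q/2$ cannot be lowered, and the power $\rho^{-2}$ cannot be made more singular.
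\end{remark}

\section{Failure at the critical exponent}\label{s5}

We now show that the arithmetic hypothesis in Theorem \ref{sucp}(2) cannot be dropped.

\begin{theorem}\label{counter}
Let $n,m\ge2$. Suppose that, for some $c_0>0$ and $\vartheta\ge1$,
\begin{equation}\label{dioph}
\dist(j\alpha,\mathbb Z)\ge c_0j^{-\vartheta}\quad(j\in\mathbb N),\qquad Q>4+2\vartheta(\alpha m+5).
\end{equation}
Then there are a complex potential $V\in L^{Q/2}(\R^{n+m})$ and a locally bounded solution $u\in W^{1,2}_{\alpha,\rm loc}$ of $\Delta_\alpha u=Vu$ that vanishes to infinite order at the origin, but not identically in any neighborhood of it.
\end{theorem}

For example, the theorem applies when $\alpha=\sqrt2$, $m=2$ and $n\ge15$. An irrational number that is not a Liouville number satisfies the first condition in \eqref{dioph} for some $\vartheta$, and the second then holds for large $n$. Together with Theorem \ref{sucp}, this gives the following characterization.

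\begin{corollary}
Let $\alpha>0$. Strong unique continuation at degenerate points holds for all $V\in L^{Q/2}_{\rm loc}$ and all $n,m\ge1$ if and only if $\alpha$ is rational or a Liouville number.
\end{corollary}

For the rest of this section we assume the hypotheses of Theorem \ref{counter}. We put $d=n+m$ and fix $\kappa$ with
\begin{equation}\label{kappa}
\frac{\alpha m+5}{Q-4}<\kappa<\frac1{2\vartheta}.
\end{equation}
Constants may also depend on $\kappa$, $\vartheta$ and $c_0$.

\subsection{The Green operator}
Let $\varsigma=(|x|/\rho)^{2a}$ and $\omega_2=y/|y|$. Then
\[
{\rm d}\Omega=c\,\varsigma^\mu(1-\varsigma)^{m/2-1}\dd\varsigma\dd\omega_1\dd\omega_2 .
\]
The functions
\begin{equation}\label{basis}
|x|^\ell Y_\ell(\omega_1)\,|y|^jY_j(\omega_2)\,\rho^{2ak}P_k^{(\mu_\ell,\,j+m/2-1)}(1-2\varsigma)
\end{equation}
are $C^2$, Grushin-harmonic and homogeneous of degree $\ell+a(j+2k)$. They form an orthogonal basis of $L^2({\rm d}\Omega)$. This is proved in \cite[Section 3.1]{DL} for integer $\alpha$. That proof uses only the differential equation and the completeness of the Jacobi polynomials, so it applies to every $\alpha>0$. We list the normalized basis as $H_1,H_2,\dots$, with degrees $d_1,d_2,\dots$, and we write $\|w\|_{(\rho)}=\|w\circ\delta_\rho\|_{L^2({\rm d}\Omega)}$.

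Let $\mathcal D=\{w\in L^q:\nabla_\alpha w\in L^2\}$. By \eqref{sob}, for $f\in L^p$ the equation $-\Delta_\alpha w=f$ has a unique solution $w=Gf$ in $\mathcal D$.

\begin{lemma}\label{green}
Let $f\in C_0^\infty(\{x\ne0\})$. Then $Gf$ is bounded, and it is smooth where $x\ne0$. In any ball $B_R$ disjoint from $\supp f$,
\[
Gf=\sum_iM_i(f)H_i,\qquad M_i(f)=\frac1{2d_i+Q-2}\int f\,\overline{H_i}\,\rho^{2-Q-2d_i}\dd z,
\]
with convergence in each norm $\|\cdot\|_{(\rho)}$, $\rho<R$. Any finite number of the $M_i(f)$ can be prescribed, with $f$ supported in any given nonempty open subset of $\{x\ne0\}$.
\end{lemma}

\begin{proof}
We have $|f|\le C_f\,\rho^{-2}\psi\one_A$ for some shell $A$. By \eqref{radial}, $G$ maps the right side to a bounded function of $\rho$. So $Gf$ is bounded by the weak maximum principle. Smoothness follows from elliptic regularity.

Test the equation against $\chi(t)\overline{H_i}$ and use \eqref{radial}. The coefficient $w_i(t)$ of $Gf$ along $H_i|_\Omega$ then solves
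\[
-w_i''-(Q-2)w_i'+d_i(d_i+Q-2)w_i=e^{2t}\int_\Omega f(\delta_{e^t}\omega)\overline{H_i(\omega)}\dd\omega .
\]
Since $Gf\in L^q$, the solution $e^{(2-Q-d_i)t}$ is absent as $t\to-\infty$, and $e^{d_it}$ is absent as $t\to+\infty$. Variation of constants gives the formula for $M_i(f)$.

The functions $\overline{H_i}\rho^{2-Q-2d_i}$ are linearly independent and real analytic on the connected set $\{x\ne0\}$. They are therefore independent on every nonempty open subset, which proves the last claim.
\end{proof}

Write $x=(x_1,x_2,x')$, $y=(y_1,y_2,y')$, $\mathsf x=x_1+ix_2$ and $\mathsf y=y_1+iy_2$. The monomial $Y=\mathsf x^\ell\mathsf y^N$ is Grushin-harmonic of degree $\deg Y=\ell+aN$. We call a function \emph{invariant} if it is unchanged by the rotations of $\mathsf x$ and of $\mathsf y$.

\begin{lemma}\label{positive}
Let $Y=\mathsf x^\ell\mathsf y^N$, and let $f=Y\tilde f\in L^p$ with $\tilde f\ge0$ invariant. Then $Gf=YU$ with $U\ge0$ invariant. If $f\in C_0^\infty(\{x\ne0\})$, the expansion of $Gf$ at the origin consists of a multiple of $Y$ and of terms of degree at least $\deg Y+1$.
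\end{lemma}

\begin{proof}
Let $e^{i\Theta}=Y/|Y|$. By uniqueness, $Gf=e^{i\Theta}w$ with $w$ invariant. For invariant $\phi$ with $e^{i\Theta}\phi\in\mathcal D$, the equation reads
\[
\int\left(\nabla_\alpha w\cdot\nabla_\alpha\bar\phi+|\nabla_\alpha\Theta|^2w\bar\phi\right)\dd z=\int|f|\,\bar\phi\dd z .
\]
The choices $\phi=\operatorname{Im}w$ and $\phi=\min(\operatorname{Re}w,0)$ are admissible, because almost every line parallel to a coordinate axis misses $\{\mathsf x\mathsf y=0\}$. They show that $w$ is real and nonnegative.

A spherical harmonic that transforms like $\mathsf x^\ell$ under rotations of $\mathsf x$ has degree at least $\ell$, with equality only for multiples of $\mathsf x^\ell$. The same holds in $y$. The last claim now follows from \eqref{basis}.
\end{proof}

\subsection{Passing from one harmonic to the next}
Call $Y=\mathsf x^\ell\mathsf y^N$ \emph{balanced} if $|\ell-aN|\le5a\sqrt{\deg Y}$. Let $\lambda$ be large, put $L=\lceil\lambda^\kappa\rceil$ and $\varsigma_0=2\varsigma-1$, and define
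\begin{align*}
\mathcal B_\pm&=\left\{\omega\in\Omega:\ 6\le\pm\sqrt\lambda\,\varsigma_0\le10,\ \ \sqrt\lambda\,|x'|\le|x|,\ \ \sqrt\lambda\,|y'|\le|y|\right\},\\
\mathcal T_\pm(I)&=\{\delta_{e^t}\omega:\ t\in I,\ \omega\in\mathcal B_\pm\}.
\end{align*}
The sets $\mathcal B_\pm$ have measure comparable to $\lambda^{-(d-3)/2}$, both for ${\rm d}\omega$ and for ${\rm d}\Omega$.

Let $Y$ be balanced, with degree in $[\lambda,\lambda+1]$. On $\Omega$, the function $|Y|^2$ is a constant multiple of
\[
(1+\varsigma_0)^{\ell/a}(1-\varsigma_0)^N\left(1-\frac{|x'|^2}{|x|^2}\right)^\ell\left(1-\frac{|y'|^2}{|y|^2}\right)^N .
\]
The first two factors equal $(1-\varsigma_0^2)^{\min(\ell/a,N)}(1\pm\varsigma_0)^{|\ell/a-N|}$. So the product is at least $c$ on $\mathcal B_\pm$, and everywhere it is at most
\[
C\exp\left(-c\lambda\Bigl(\varsigma_0^2+\frac{|x'|^2}{|x|^2}+\frac{|y'|^2}{|y|^2}\Bigr)\right).
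\]
Integrating this Gaussian bound, we find that
\begin{equation}\label{mass}
|Y|^2\ge c\,\lambda^{(d-3)/2}\,\|Y\|_{(1)}^2\qquad\text{on }\mathcal B_\pm .
\end{equation}

The next lemma switches $Y$ on by means of a weak source in a long tube.

\begin{lemma}\label{ramp}
Let $\lambda$ be large and let $Y$ be balanced, with degree in $[\lambda,\lambda+1]$. Let $t_1\in\R$ and choose a sign. There is a smooth function $f$ supported in $\mathcal T_\pm([t_1-L,t_1])$ such that:
\begin{enumerate}
\item $|f|\le C\lambda L^{-1}\rho^{-2}|Y|$;
\item near the origin, $Gf$ equals $Y$ plus terms of degree at least $\lambda+1$;
\item on $\mathcal T_+(\R)\cup\mathcal T_-(\R)$, the quotient $U=Gf/Y$ satisfies $0\le U\le2$, and
\[
U\le\tfrac14\quad\text{for }t\ge t_1+1,\qquad U\ge\tfrac12\quad\text{for }t\le t_1-2L .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By dilation we may take $t_1=0$. Put $\lambda_Y=\deg Y$ and $\Lambda_Y=2\lambda_Y+Q-2$.

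{\rm (I)} Choose a smooth invariant function $0\le b\le1$ supported in $\mathcal T_\pm([-1,0])$ and equal to $1$ on half of that set, as measured by $\nu$. Let $f_0=\lambda\rho^{-2}\psi\,bY$ and $Gf_0=YU_0$. If $b$ is replaced by $\one_{[-1,0]}(t)$, then by \eqref{radial} the function $U_0$ is replaced by
\[
\frac\lambda{\Lambda_Y}\int_{-1}^0\min\bigl(1,e^{-\Lambda_Y(t-t')}\bigr)\dd t' .
\]
Lemma \ref{positive} therefore gives
\begin{equation}\label{U0}
0\le U_0\le\min(1,e^{-\Lambda_Yt}).
\end{equation}
By Lemma \ref{green}, the coefficient of $Y$ in $Gf_0$ is
\[
\gamma=\frac{\lambda}{\Lambda_Y\|Y\|_{(1)}^2}\iint b\,|Y(\omega)|^2\dd\Omega\dd t ,
\]
and \eqref{mass} shows that $c\le\gamma\le1$.

By \eqref{U0}, $\|Gf_0\|_{(1/e)}\le e^{-\lambda_Y}\|Y\|_{(1)}$. The remaining terms of the expansion have degree at least $\lambda_Y+1$, so
\[
\|Gf_0-\gamma Y\|_{(\rho)}\le e\,\rho^{\lambda_Y+1}\|Y\|_{(1)},\qquad\rho\le e^{-1}.
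\]
Near $\mathcal B_\pm$ the operator $\Delta_\alpha$ is uniformly elliptic with smooth coefficients. After a dilation, apply the interior $L^2$--$L^\infty$ estimate on a Euclidean ball of radius $1/\lambda$, and divide by $|Y|$ using \eqref{mass}. This gives
\begin{equation}\label{U1}
|U_0-\gamma|\le C\lambda^{d/2}e^t\qquad\text{on }\mathcal T_+(\R)\cup\mathcal T_-(\R)
\end{equation}
for $t\le-2$. For larger $t$, the same bound follows from \eqref{U0}.

{\rm (II)} Set
\[
f=\frac{\lambda\rho^{-2}\psi Y}{\gamma L}\sum_{j=0}^{L-1}b\circ\delta_{e^j},\qquad\text{so that}\qquad U=\frac1{\gamma L}\sum_{j=0}^{L-1}U_0\circ\delta_{e^j}.
\]
Properties (1) and (2) are immediate. For $t\ge1$, \eqref{U0} gives $U\le Ce^{-\Lambda_Y}$. For $t\le-2L$, \eqref{U1} gives $|U-1|\le C\lambda^{d/2}e^{-L}$.

For general $t$, each term with $t+j\le-d\log\lambda$ is at most $\gamma+C\lambda^{-d/2}$, by \eqref{U1}. The other terms add up to $O(\log\lambda)$, by \eqref{U0}. Hence $U\le1+O(\lambda^{-d/2}+L^{-1}\log\lambda)$, and (3) follows for large $\lambda$.
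\end{proof}

\begin{lemma}\label{step}
Let $\lambda$ be large. Let $Y=\mathsf x^\ell\mathsf y^N$ and $Y'=\mathsf x^{\ell+P}\mathsf y^{N-M}$ be balanced, with degrees $\lambda$ and $\lambda+\theta$, where
\[
\sqrt\lambda\le|M|\le2\sqrt\lambda,\qquad 0<\theta\le\lambda^{-\kappa}.
\]
Then there are a compact set $T\subset\{x\ne0\}$ with nonempty interior, a smooth function $\phi$ supported in $T$, and a number $A>0$ with the following properties. Near the origin, $w=Y+G\phi$ equals $AY'$ plus terms of degree greater than $\lambda+\theta$. Moreover, $w$ has no zero on $T$, and
\begin{equation}\label{cost}
\int_T|\phi/w|^{Q/2}\dd z\le C\lambda^{-\varkappa},\qquad \varkappa=\frac{\kappa(Q-2)-\alpha m-3}2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $P=aM+\theta$, there is a constant $A>0$ such that, on $\mathcal T_\pm(\R)$,
\begin{align*}
\log\frac{A|Y'|}{|Y|}&=\theta t+\frac P{2a}\log(1+\varsigma_0)-\frac M2\log(1-\varsigma_0)+O(\lambda^{-1/2})\\
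&=\theta t+M\varsigma_0+O(\lambda^{-1/2}).
\end{align*}
Define
\[
T^{\rm out}=\mathcal T_{-\sgn M}([-L,0]),\qquad T^{\rm in}=\mathcal T_{\sgn M}([-3L,-2L]),
\]
and let $T$ be their union. We have $M\varsigma_0\le-6$ on $T^{\rm out}$, $M\varsigma_0\ge6$ on $T^{\rm in}$, and $-3-o(1)\le\theta t\le0$ on both. Thus
\[
A|Y'|\le|Y|/8\quad\text{on }T^{\rm out},\qquad A|Y'|\ge4|Y|\quad\text{on }T^{\rm in}.
\]

Apply Lemma \ref{ramp} to $Y$ in $T^{\rm in}$ and to $Y'$ in $T^{\rm out}$, obtaining $Gf=YU$ and $Gf'=Y'U'$. With $\phi=Af'-f$,
\[
w=(1-U)Y+AU'Y' .
\]
The expansion at the origin has the required form, because $\theta<1$. On $T^{\rm out}$ we have $U\le1/4$ and $U'\le2$, so $|w|\ge|Y|/2$. On $T^{\rm in}$ we have $|1-U|\le1$ and $U'\ge1/2$, so $|w|\ge|Y|$. In both cases $|\phi/w|\le C\lambda L^{-1}\rho^{-2}$. The integral in \eqref{cost} is therefore at most
\[
C(\lambda/L)^{Q/2}\,\nu(T)\le C\lambda^{(1-\kappa)Q/2+\kappa-(d-3)/2}.
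\]
Since $Q-d=\alpha m$, the exponent equals $-\varkappa$.
\end{proof}

\subsection{Construction of the solution}

\begin{proof}[Proof of Theorem \ref{counter}]
{\rm (I)} \emph{The chain.} Let $Y=\mathsf x^\ell\mathsf y^N$ be balanced, of large degree $\lambda$, and put $J=\lfloor\sqrt\lambda\rfloor$. Dirichlet's theorem provides coprime integers $j_1,j$ with $1\le j\le J$ and $|ja-j_1|\le1/J$. By \eqref{dioph}, $j\ge(c_0J)^{1/\vartheta}$. Modulo $1$, any $j$ consecutive multiples of $a$ lie within $1/j$ of $j$ equally spaced points. They thus meet every arc of length $4/j$, and $4/j<\lambda^{-\kappa}/2$ by \eqref{kappa}.

We can therefore find integers $M$ and $P$, with $M$ of either prescribed sign, such that
\[
\sqrt\lambda\le|M|\le2\sqrt\lambda,\qquad \theta=P-aM\in[\lambda^{-\kappa}/2,\lambda^{-\kappa}].
\]
Take $M<0$ if $\ell\ge aN$, and $M>0$ otherwise. Passing to $\mathsf x^{\ell+P}\mathsf y^{N-M}$ adds $2aM+\theta$ to $\ell-aN$, so the new monomial is again balanced.

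Iteration gives balanced monomials $Y_{(1)},Y_{(2)},\dots$ with degrees $\lambda_k\uparrow\infty$, and Lemma \ref{step} applies to each consecutive pair. Denote its output by $T_k,\phi_k,w_k,A_k$. An interval $[\lambda,\lambda+1]$ contains $O(\lambda^\kappa)$ of the $\lambda_k$, and \eqref{kappa} gives $\varkappa-\kappa>1$. Hence
\begin{equation}\label{summable}
\sum_k\lambda_k^{-\varkappa}<\infty .
\end{equation}

{\rm (II)} \emph{The induction.} We construct $u_k=Y_{(1)}+Gf_k$, with $f_k\in C_0^\infty(\{x\ne0\})$, such that near the origin
\begin{equation}\label{ind}
u_k=c_kY_{(k)}+\sum_{d_i>\lambda_k}b_iH_i,\qquad c_k\ne0 .
\end{equation}
Start with $f_1=0$, and suppose that $u_k$ is given. For each $i$ with $\lambda_k<d_i\le\lambda_{k+1}$, Lemma \ref{green} provides a smooth $\chi_i$ supported in $T_k$ such that $G\chi_i$ equals $H_i$ plus terms of degree greater than $\lambda_{k+1}$. For $0<\varepsilon<1$, set
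\begin{gather*}
\phi_{k,\varepsilon}=c_k\phi_k-\sum_{\lambda_k<d_i\le\lambda_{k+1}}b_i\,\varepsilon^{d_i-\lambda_k}\chi_i,\\
f_{k+1}=f_k+\varepsilon^{\lambda_k-2}\phi_{k,\varepsilon}\circ\delta_{1/\varepsilon},\qquad
v_k=u_{k+1}-u_k=\varepsilon^{\lambda_k}(G\phi_{k,\varepsilon})\circ\delta_{1/\varepsilon}.
\end{gather*}
Then \eqref{ind} holds for $k+1$, with $c_{k+1}=c_kA_k\varepsilon^{\lambda_k-\lambda_{k+1}}$.

The function $G\phi_{k,\varepsilon}$ is a combination, with bounded coefficients, of finitely many fixed bounded functions in $\mathcal D$. None of them has terms of degree below $\lambda_k$. Consequently
\[
\|v_k\|_\infty+\|\nabla_\alpha v_k\|_2\le C_k\varepsilon^{\lambda_k},\qquad
\|v_k\|_{(\rho)}\le C_k\min(\varepsilon,\rho)^{\lambda_k}\le C_k\,\varepsilon\,\rho^{\lambda_k-1}.
\]
As $\varepsilon\to0$, we have $\phi_{k,\varepsilon}\to c_k\phi_k$ uniformly. By \eqref{ind} and interior elliptic estimates, we also have $\varepsilon^{-\lambda_k}u_{k+1}\circ\delta_\varepsilon\to c_kw_k$ uniformly on $T_k$. The integral in \eqref{cost} is invariant under this rescaling. We may thus fix $\varepsilon=\varepsilon_k$ so small that, with $T_k^*=\delta_{\varepsilon_k}T_k$:
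\begin{enumerate}
\item[(a)] $T_k^*\subset B_{1/k}$, and $T_k^*$ is disjoint from $T_1^*,\dots,T_{k-1}^*$;
\item[(b)] $\|v_k\|_\infty+\|\nabla_\alpha v_k\|_2\le2^{-k}$, and $\|v_k\|_{(\rho)}\le2^{-k}\rho^{\lambda_k-1}$ for all $\rho>0$;
\item[(c)] $u_{k+1}$ has no zero on $T_k^*$, and $\int_{T_k^*}|f_{k+1}/u_{k+1}|^{Q/2}\dd z\le2C\lambda_k^{-\varkappa}$;
\item[(d)] $|v_k|\le2^{j-k-1}|u_{j+1}|$ on $T_j^*$ for every $j<k$.
\end{enumerate}

{\rm (III)} \emph{The limit.} By (b), $u=\lim u_k$ is locally bounded and belongs to $W^{1,2}_{\alpha,\rm loc}$. By (d), $|u|\ge|u_{k+1}|/2>0$ on $T_k^*$. In particular, $u$ does not vanish identically near the origin.

Define $V=-f_{k+1}/u$ on $T_k^*$ and $V=0$ elsewhere. By (c) and \eqref{summable}, $V\in L^{Q/2}$. Since $Vu\in L^1$, we have $f_k\to-Vu$ in $L^1$. Hence $\Delta_\alpha u=Vu$ in all of $\R^{n+m}$.

By (b) and \eqref{ind}, $\|u\|_{(\rho)}=O(\rho^{\lambda_k-1})$ as $\rho\to0$, for every $k$. So $\int_{B_\varepsilon}|u|^2|x|^{2\alpha}\dd z$ decays faster than any power of $\varepsilon$. Splitting $B_\varepsilon$ at $|x|=\varepsilon^N$ gives
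\[
\int_{B_\varepsilon}|u|^2\dd z\le C\varepsilon^{nN}\|u\|^2_{L^\infty(B_1)}+\varepsilon^{-2\alpha N}\int_{B_\varepsilon}|u|^2|x|^{2\alpha}\dd z=O(\varepsilon^{nN})
\]
for every $N$. Thus $u$ vanishes to infinite order at the origin.
\end{proof}

\section*{Conclusions}
The Lebesgue threshold for strong unique continuation at degenerate points of $\Delta_\alpha$ is $Q/2$, for every $\alpha>0$ and in every dimension. The endpoint is included for all rational $\alpha$, and it is included in all dimensions exactly when $\alpha$ is rational or Liouville.

We have not decided the endpoint for the triples $(n,m,\alpha)$ covered by neither \eqref{gap} nor Theorem \ref{counter}. In these cases $n\ge2$, $\alpha$ is Diophantine, and either $m=1$ or the dimensions violate \eqref{dioph}. Hardy potentials also remain open when \eqref{gap} fails. Finally, the potential in Theorem \ref{counter} is complex, and we do not know whether it can be chosen real.

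\end{document}
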